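# Optimal regularity for vectorial obstacle and Bernoulli problems with rough targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal interior regularity in two classical vector-valued problems: the obstacle problem with an arbitrary closed convex constraint, or more generally a constraint of positive reach, and the Bernoulli problem with an arbitrary bounded potential. The estimates suggested by the scalar theory, $C^{1,1}$ and Lipschitz respectively, are both false. We prove instead that the *square* of the highest derivative has bounded mean oscillation, with constants independent of the target. This gives the modulus of continuity $r\sqrt{\log(1/r)}$, and we construct minimizers that attain it. The proof adapts a scheme of De Philippis, Hirsch and Nahon.

## 1. Introduction

### 1.1. Background

Let $B_r$ be the ball of radius $r$ centered at the origin of $\mathbb R^d$, $d\ge2$. We consider maps $u\in H^1(B_2,\mathbb R^m)$ and two energies. The first defines the obstacle problem for a closed set $K\subset\mathbb R^m$:
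$$\int_{B_2}\Big(\tfrac12|\nabla u|^2+f\cdot u\Big),\qquad u\in K\ \text{a.e.}\tag{1.1}$$
The second defines the Bernoulli problem for a bounded Borel potential $W:\mathbb R^m\to\mathbb R$:
$$\int_{B_2}\big(|\nabla u|^2+W(u)\big).\tag{1.2}$$
A *minimizer* is an admissible map with least energy among the admissible maps having the same boundary values.

Problem (1.1) contains the scalar and double obstacle problems, the $N$-membranes problem, phase fields with values in a simplex, and eigenvalue constraints on matrix fields. For $f=0$ it contains harmonic maps with obstacles [HW79, D87]. Problem (1.2) contains the one-phase, two-phase and vectorial Bernoulli problems, together with their smooth approximations.

Linear theory gives the following. If $K$ is convex and $f$ is bounded, then $\Delta u$ is bounded, so $\nabla^2u\in\mathrm{BMO}$ and $\nabla u$ has modulus of continuity $r\log(1/r)$. For (1.2), comparison with harmonic maps gives $\nabla u\in\mathrm{BMO}$, and the same modulus for $u$. The basic regularity question is whether this logarithm is really present. It has been removed in the following cases.

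- For (1.1), minimizers are $C^{1,1}$ when $m=1$, by Frehse's theorem [F72]. The same holds for the $N$-membranes problem, introduced in [CV85], by work of Savin and Yu [SY19].
- Continuous minimizers of (1.1) with $f=0$ are $C^{1,1}$ when $\partial K$ is smooth, see [FKS24]. Liu [L26] recently lowered the assumption to $\partial K\in C^{1,1}$, and showed that $\partial K\in C^{1,\alpha}$ is not enough. For the different system $\Delta u=u/|u|$, see [DTW26].
- For (1.2), minimizers are Lipschitz in the one-phase and two-phase problems [AC81, ACF84], and when $W=\chi_{\mathbb R^m\setminus\{0\}}$ [CSY18]. De Philippis, Hirsch and Nahon [DHN26] extended the last result to general elliptic systems of any order.
- For $m=1$ and smooth $W$, the gradient is controlled through Modica's function $|\nabla u|^2-W(u)$ [M85]. Modica's pointwise inequality fails for systems [S15].

Each of these results uses some structure of the target: finitely many flat faces, a two-sided curvature bound, a single well, or the order of the real line. We ask what remains true without it. **What is the optimal regularity in (1.1) for an arbitrary convex set, and in (1.2) for an arbitrary bounded potential?** We know of no formal conjecture in print. To our knowledge, in neither problem was there an improvement of the logarithmic modulus, or an example in which the scalar regularity fails.

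### 1.2. Main results

Both upper bounds follow from one abstract statement. We write $A_B$ for the average of $\phi$ over a ball $B$. A ball is *small* if its center lies in $B_{3/4}$ and its radius is at most $1/8$.

**Theorem 1.** *Let $\phi\in L^2(B_1,\mathbb R^p)$ and $\Lambda\ge\|\phi\|_{L^2(B_1)}$. Assume that for every ball $B\subset B_1$ there is a harmonic map $\phi_B$ with*
$$\frac1{|B|}\int_B|\phi-\phi_B|^2\le\Lambda^2,\tag{H1}$$
*and that for every small ball $B$ there is a harmonic function $h_B$ with*
$$\frac1{|B|}\int_B|A_B\cdot\phi-h_B|^2\le\Lambda^4.\tag{H2}$$
*Then, with $C=C(d)$,*
$$\big[|\phi|^2\big]_{\mathrm{BMO}(B_{3/4})}\le C\Lambda^2,\qquad\int_{B_{1/2}}\exp\Big(\frac{|\phi|^2}{C\Lambda^2}\Big)\le C.$$
*If moreover $\phi=\nabla w$, then for $x,y\in B_{1/2}$,*
$$|w(x)-w(y)|\le C\Lambda|x-y|\sqrt{\log(2/|x-y|)}.$$

#### 1.2.1. The obstacle problem

A closed set $K$ has *reach at least* $\rho$ if each point at distance less than $\rho$ from $K$ has a unique nearest point in $K$. Convex sets are those with $\rho=\infty$. Positive reach is a one-sided curvature bound, and allows arbitrary convex edges and corners.

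**Theorem 2.** *Let $K\subset\mathbb R^m$ have reach at least $\rho\in(0,\infty]$, let $f\in C^\alpha(B_2,\mathbb R^m)$ with $\alpha\in(0,1)$, and let $u$ minimize (1.1). If $\rho<\infty$, assume that $u$ is Lipschitz. Set*
$$\Lambda=\|u\|_{L^2(B_2)}+\|f\|_{C^\alpha(B_2)}+\rho^{-1}\|\nabla u\|^2_{L^\infty(B_2)},$$
*the last term being absent for convex $K$. Then $[|\nabla^2u|^2]_{\mathrm{BMO}(B_{3/4})}\le C\Lambda^2$, and*
$$|\nabla u(x)-\nabla u(y)|\le C\Lambda|x-y|\sqrt{\log(2/|x-y|)}\qquad(x,y\in B_{1/2}),$$
*where $C$ depends only on $d$ and $\alpha$.*

The constant depends neither on $K$ nor on $m$. When $\rho<\infty$, minimizers can be discontinuous, so some assumption is needed. Continuous minimizers are locally Lipschitz, by (3.4) below and the regularity theory of systems with quadratic growth [G83].

The modulus is optimal. In particular, Frehse's theorem does not extend to convex constraints.

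**Theorem 3.** *Let $d\ge2$ and $m\ge4$. In each of the two cases*

1. *$K$ is convex and $f$ is constant,*
2. *$K$ has positive reach and $f=0$,*

*there are such data, with $K$ compact, and a Lipschitz minimizer $u$ of (1.1) satisfying*
$$|\nabla u(x)-\nabla u(0)|\ge c|x|\sqrt{\log(1/|x|)}\qquad\text{for }x\in B_1\cap(\mathbb R^2\times\{0\}),$$
*with $c>0$.*

The same method gives bounded Hessians under mild additional structure.

**Proposition 4.** *In the setting of Theorem 2, $\nabla^2u\in L^\infty(B_{1/2})$ if either*

1. *$K$ is a convex polyhedron, or*
2. *$K$ is the closure of a $C^1$ domain whose unit normal is Dini continuous.*

The first case contains the $N$-membranes problem. The second shows that, for Lipschitz minimizers, one of the two curvature bounds in the hypothesis $\partial K\in C^{1,1}$ of [L26] can be relaxed to a Dini condition. By Theorem 3 it cannot be dropped.

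#### 1.2.2. The Bernoulli problem

**Theorem 5.** *Let $W$ be bounded and Borel, let $u$ minimize (1.2), and set $\Lambda^2=\|\nabla u\|_{L^2(B_2)}^2+\sup|W|$. Then $[|\nabla u|^2]_{\mathrm{BMO}(B_{3/4})}\le C\Lambda^2$, and*
$$|u(x)-u(y)|\le C\Lambda|x-y|\sqrt{\log(2/|x-y|)}\qquad(x,y\in B_{1/2}),$$
*where $C$ depends only on $d$.*

**Theorem 6.** *Let $d\ge2$.*

1. *If $m\ge3$, there are a closed $C^1$ hypersurface $\Sigma\subset\mathbb R^m$ and a minimizer $u$ of $\int(|\nabla u|^2+\chi_{u\notin\Sigma})$ such that $|u(x)-u(0)|\ge c|x|\sqrt{\log(1/|x|)}$ for $x\in B_1\cap(\mathbb R^2\times\{0\})$.*
2. *If $m\ge2$, there are a bounded Borel potential and a minimizer of (1.2) that is not Lipschitz near the origin.*

The failure is already visible for smooth potentials.

**Proposition 7.** *Let $d\ge2$, and let $\Lambda$ be as in Theorem 5. The estimate $\|\nabla u\|_{L^\infty(B_{1/2})}\le C(d,m)\Lambda$ holds for all smooth bounded $W$ and all minimizers of (1.2) if and only if $m=1$.*

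**Remark 8.** The optimal modulus is thus determined for $m\ge4$ in (1.1), and for $m\ge3$ in (1.2). We do not know whether $C^{1,1}$ regularity holds for all convex sets when $m=2,3$. For (1.2) with $m=2$, our example only grows like $r(\log(1/r))^{1/4}$.

### 1.3. Idea of the proof

We follow the two-step scheme of [DHN26], which has forerunners in [ALS13, FS14]. The first step, taken unchanged, compares $\phi$ with harmonic maps at every scale and gives $\phi\in\mathrm{BMO}$. It remains to control the averages $A_B$. The key idea of [DHN26] is that a large average weakens the error that could make it grow. In their problem the error is measured by the zero set, which becomes sparse, and the averages stay bounded.

In our problems the error need not become small, and the averages can be unbounded. However, the *component of the error in the direction of $A_B$* is $O(1/|A_B|)$. This is hypothesis (H2), and it allows us to run the first step a second time, on $A_B\cdot\phi$.

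In (1.1), hypothesis (H2) comes from Harnack's inequality. The reaction of the obstacle is normal to $K$, and $u$ grows at most quadratically in normal directions, so the reaction is almost orthogonal to a large Hessian. In (1.2), it comes from linearizing the inner variation at $A_B$.

For the examples we write down the map first and choose the target afterwards.

### 1.4. Notation and organization of the paper

Theorem 1 is proved in Section 2. Section 3 treats the obstacle problem, and Section 4 the Bernoulli problem.

We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $d$ and, in Section 3, on $\alpha$. Norms of vectors and tensors are Euclidean. When a center $z$ is fixed, $A_r$ is the average of $\phi$ over $B_r(z)$, and
$$D(\psi,r)=\inf_{c}\Big(\frac1{|B_r|}\int_{B_r(z)}|\psi-c|^2\Big)^{1/2}.$$

## 2. Proof of Theorem 1

The next two statements are the first step of [DHN26], in the case of harmonic comparison maps.

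**Lemma 9.** *If $h$ is harmonic in $B_r(z)$ and $\int_{B_r(z)}|\psi-h|^2\le\varepsilon^2|B_r|$, then*
$$D(\psi,r/2)\le\tfrac12D(\psi,r)+C(d)\varepsilon.$$

*Proof.* Expanding $h$ in homogeneous harmonic polynomials gives $D(h,r/2)\le\frac12D(h,r)$. Hence
$$D(\psi,r/2)\le\tfrac12D(h,r)+2^{d/2}\varepsilon\le\tfrac12D(\psi,r)+(2^{d/2}+\tfrac12)\varepsilon.\qquad\square$$

**Corollary 10.** *Assume $\|\phi\|_{L^2(B_1)}\le\Lambda$ and (H1). For every small ball $B=B_r(z)$ and every $s\in[r/2,r]$,*
$$\frac1{|B|}\int_B|\phi-A_r|^4\lesssim\Lambda^4,\qquad|A_s-A_r|\lesssim\Lambda,\qquad|A_r|\lesssim\Lambda\log(1/r).$$

*Proof.* For centers in $B_{7/8}$ and radii in $(1/16,1/8]$ we have $D(\phi,r)\lesssim\Lambda$. By Lemma 9, this extends to all smaller radii.

The first bound is then the John–Nirenberg inequality, applied to the scalar function $|\phi-A_r|$ in $B$. The second follows from $|A_s-A_r|\le2^{d/2}D(\phi,r)$. The third follows by summing over dyadic scales. $\square$

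*Proof of Theorem 1.* Fix $z\in B_{3/4}$. For $r\le1/8$, set $E(r)=D(A_r\cdot\phi,r)$. By (H2) and Lemma 9,
$$D(A_r\cdot\phi,r/2)\le\tfrac12E(r)+C\Lambda^2.$$
Replacing $A_r$ by $A_{r/2}$ on the left costs at most $|A_r-A_{r/2}|\,D(\phi,r/2)\lesssim\Lambda^2$. Therefore
$$E(r/2)\le\tfrac12E(r)+C\Lambda^2.$$
For $r\in(1/16,1/8]$ we have $E(r)\le|A_r|D(\phi,r)\lesssim\Lambda^2$. It follows that $E(r)\lesssim\Lambda^2$ for all $r\le1/8$.

Since $|\phi|^2-|A_r|^2=2A_r\cdot(\phi-A_r)+|\phi-A_r|^2$, we obtain
$$\frac1{|B_r|}\int_{B_r(z)}\big||\phi|^2-|A_r|^2\big|\le2E(r)+D(\phi,r)^2\lesssim\Lambda^2.\tag{2.1}$$
On balls of radius larger than $1/8$, the mean oscillation of $|\phi|^2$ is controlled by $\|\phi\|_{L^2}^2$. This proves the BMO bound, and the John–Nirenberg inequality gives the exponential integrability.

Summing (2.1) over dyadic scales shows that the mean of $|\phi|^2$ on $B_r(z)$ is $\lesssim\Lambda^2\log(1/r)$. If $\phi=\nabla w$, Poincaré's inequality shows that the means of $w$ on $B_r(z)$ and $B_{r/2}(z)$ differ by $\lesssim\Lambda r\sqrt{\log(1/r)}$. Morrey's telescoping argument gives the modulus of continuity. $\square$

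## 3. The obstacle problem

### 3.1. The upper bound

Let $\Pi$ be the nearest point projection onto $K$. We use two facts from [Fe59, Th. 4.8]. First, for $\delta<\rho$, the map $\Pi$ is Lipschitz on $\{\mathrm{dist}(\cdot,K)\le\delta\}$ with constant $(1-\delta/\rho)^{-1}$. Second, every outer unit normal $n$ at $a\in K$ satisfies
$$n\cdot(b-a)\le\frac{|b-a|^2}{2\rho}\qquad\text{for all }b\in K.\tag{3.1}$$
This applies in particular to the direction of $p-\Pi(p)$ at $a=\Pi(p)$.

Let $a,b\in K$, $s\in[0,1]$, $p=(1-s)a+sb$, and suppose that $\delta=\mathrm{dist}(p,K)<\rho$. Apply (3.1) at $\Pi(p)$ to $a$ and to $b$, and average with weights $1-s$ and $s$. This gives $2\rho\delta\le\delta^2+s(1-s)|a-b|^2$, whence
$$\mathrm{dist}\big((1-s)a+sb,K\big)\le s|a-b|^2/\rho.\tag{3.2}$$

In this subsection and the next, $u$ and $\Lambda$ are as in Theorem 2, and $\nu=\Delta u-f$.

**Lemma 11.** *We have $|\nu|\le\Lambda$. Moreover, for almost every $x$,*
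$$\nu(x)\cdot(a-u(x))\le\Lambda\rho^{-1}|a-u(x)|^2\qquad\text{for all }a\in K.\tag{3.3}$$

*Proof.* Let $\varphi\in H^1\cap L^\infty$ have compact support. Suppose that $\mathrm{dist}(u+t\varphi,K)\le t\beta$ for small $t>0$, where $\beta\ge0$ is a bounded function. The competitor $\Pi(u+t\varphi)$ has energy at most
$$\int\frac{|\nabla(u+t\varphi)|^2}{2(1-t\beta/\rho)^2}+f\cdot(u+t\varphi)+t|f|\beta.$$
At $t=0$ this equals the energy of $u$. Differentiating at $t=0^+$ gives
$$\langle\nu,\varphi\rangle\le\int\beta\big(\rho^{-1}|\nabla u|^2+|f|\big).$$
The choice $\beta=|\varphi|$ is always allowed, and shows that $\nu$ is a function with
$$|\nu|\le\rho^{-1}|\nabla u|^2+|f|\le\Lambda.\tag{3.4}$$
In particular $u\in C^1(B_2)$.

Now take $\varphi=\eta(a-u)$, with $a\in K$ and $0\le\eta\in C_c^\infty(B_2)$. By (3.2) we may choose $\beta=\eta|a-u|^2/\rho$. Letting $a$ range over a countable dense subset of $K$ gives (3.3). $\square$

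Set $\phi=\nabla^2u$. Its average on a ball has entries $A^{ij}\in\mathbb R^m$. The next lemma is the classical quadratic growth argument for the obstacle problem, applied in one direction of the target.

**Lemma 12.** *Let $B=B_r(z)$ be a small ball, $x\in B$, and $n\in\mathbb R^m$ with $|n|\le1$. If $n\cdot(u(y)-u(x))\le\Lambda|y-x|^2$ for all $y\in B_2$, then $|n\cdot A_B^{ij}|\lesssim\Lambda$.*

*Proof.* The function
$$g(y)=\Lambda|y-x|^2-n\cdot(u(y)-u(x))$$
is nonnegative, vanishes at $x$, and satisfies $|\Delta g|\lesssim\Lambda$. Harnack's inequality in $B_{8r}(x)\subset B_2$ gives $g\lesssim\Lambda r^2$ on $B_{4r}(x)\supset B_{2r}(z)$. By the interior $H^2$ estimate, the mean of $|\nabla^2g|^2$ on $B$ is $\lesssim\Lambda^2$. $\square$

*Proof of Theorem 2.* We use the following observation. Suppose that $|\Delta\psi-c|\le\varepsilon$ in a ball $B$, with $c$ constant. Let $N$ be the Newtonian potential of $(\Delta\psi-c)\chi_B$. Then
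$$\nabla^2(\psi-N)\text{ is harmonic in }B,\qquad\int_B|\nabla^2N|^2\le\varepsilon^2|B|.\tag{3.5}$$

Since $|\Delta u|\le2\Lambda$, we have $\|\phi\|_{L^2(B_1)}\lesssim\Lambda$. By (3.5), hypothesis (H1) holds with $C\Lambda$ in place of $\Lambda$.

Let $B=B_r(z)$ be small, and set $\psi^{ij}=A_B^{ij}\cdot u$. Then $A_B\cdot\phi=\sum_{i,j}\partial_{ij}\psi^{ij}$, and
$$\Delta\psi^{ij}-A_B^{ij}\cdot f(z)=A_B^{ij}\cdot(f-f(z))+A_B^{ij}\cdot\nu.$$
By Corollary 10, the first term on the right is $\lesssim\Lambda^2r^\alpha\log(1/r)\lesssim\Lambda^2$ in $B$.

For the second term, (3.3) shows that for almost every $x\in B$ the vector $n=\nu(x)/\Lambda$ satisfies
$$n\cdot(u(y)-u(x))\le\rho^{-1}|u(y)-u(x)|^2\le\Lambda|y-x|^2.$$
Lemma 12 therefore gives $|A_B^{ij}\cdot\nu(x)|\lesssim\Lambda^2$.

Applying (3.5) to each $\psi^{ij}$ yields (H2), again with $C\Lambda$. Theorem 1 concludes the proof. $\square$

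### 3.2. Bounded Hessians

**Lemma 13.** *Let $z\in B_{1/2}$ and $0<r\le R\le1/8$, and let $\pi$ be an orthogonal projection of $\mathbb R^m$. If $|\pi\nu|\le\theta(s)$ a.e. in $B_s(z)$ for every $s\in[r,R]$, then*
$$|\pi A_r-\pi A_R|\lesssim\Lambda+\sum_{k\ge0,\ 2^{-k}R\ge r}\theta(2^{-k}R).$$

*Proof.* Let $s_k=2^{-k}R$ and $D_k=D(\pi\phi,s_k)$. By (3.5) and Lemma 9, whenever $s_k\ge r$,
$$D_{k+1}\le\tfrac12D_k+C\big(\Lambda s_k^\alpha+\theta(s_k)\big).$$
Since $D_0\lesssim\Lambda$, the sum of these $D_k$ is bounded by the right-hand side of the claim. That sum controls $|\pi A_r-\pi A_R|$. $\square$

*Proof of Proposition 4.* By Lebesgue differentiation, it suffices to bound $|A_r|$ uniformly in $z\in B_{1/2}$ and $r\le1/8$. Recall that $|A_{1/8}|\lesssim\Lambda$.

(1) Write $K=\bigcap_{j\le N}\{a:n_j\cdot a\le c_j\}$ with $|n_j|=1$. Let $V_r$ be the span of those $n_j$ for which $n_j\cdot u=c_j$ somewhere in $B_r(z)$. By (3.3), $\nu\in V_r$ a.e. in $B_r(z)$. By Lemma 12, the projection of $A_r$ on $V_r$ is at most $C(K)\Lambda$.

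The spaces $V_r$ increase with $r$. Hence $(0,1/8]$ splits into at most $m+1$ intervals on which $V_r$ is constant. If $r\le R$ lie in one of them, Lemma 13 applies to the projection on $V_r^\perp$ with $\theta=0$. It gives
$$|A_r|\le|A_R|+C(K)\Lambda.$$
By Corollary 10, passing from one interval to the next costs at most $C\Lambda$.

(2) Let $r_1$ be the distance from $z$ to $\{u\in\partial K\}$. If $r_1<1/8$, let $x_0$ be a point realizing it, and let $n$ be the outer normal at $u(x_0)$. Let $\pi$ be the projection on $n^\perp$.

By (3.3), $\nu$ vanishes where $u\notin\partial K$, and is parallel to the normal at $u(x)$ elsewhere. Thus for $s\in(r_1,1/8]$,
$$|\pi\nu|\le\Lambda\,\omega(2Ls)\quad\text{in }B_s(z).$$
Here $L$ is the Lipschitz constant of $u$ in $B_1$, and $\omega$ is a Dini modulus of the normal on $\partial K\cap u(\overline{B_1})$.

Lemma 13 now bounds $\pi A_r$ for $r>r_1$, while (3.1) and Lemma 12 bound $n\cdot A_r$. For $r\le\min(r_1,1/8)$, use Lemma 13 with $\pi=\mathrm{Id}$ and $\theta=0$. $\square$

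### 3.3. Sharpness

*Proof of Theorem 3.* It is enough to treat $d=2$, $m=4$. For larger $m$, use $K\times\{0\}$. For larger $d$, extend $u$ independently of $x_3,\dots,x_d$; minimality follows by slicing.

*Step 1: the map.* For $x=re^{i\theta}\in\overline{B_2}$ and a small $\delta>0$, set
$$\ell(r)=\sqrt{\log(6/r)}\ge1,\qquad q(x)=\delta\,\ell(r)(x_1^2-x_2^2).$$
Direct computation gives
$$\Delta q=-\delta\big(2\ell^{-1}+\tfrac14\ell^{-3}\big)\cos2\theta,\qquad\delta\ell r\le|\nabla q|\lesssim\delta\ell r,\qquad|\nabla^2q|\lesssim\delta\ell.$$
Also $|\nabla\Delta q|\lesssim\delta/(\ell r)$. Hence the vector field $\Delta q\,\nabla q$ is Lipschitz, with norm $\lesssim\delta^2$.

Let $\sigma=1$ in case (1) and $\sigma=-\frac12$ in case (2), and put $F=\sigma x-\Delta q\,\nabla q$. We look for $v=\delta^{-1}x+w:\overline{B_2}\to\mathbb R^2$ such that
$$(Dv)^T\Delta v=F.\tag{3.6}$$
This is the equation $\Delta w=\delta(I+\delta Dw)^{-T}F$, which we solve with $w=0$ on $\partial B_2$. By Schauder's estimates, for small $\delta$ the associated fixed point map is a contraction of the unit ball of $C^{2,1/2}(\overline{B_2})$. Its fixed point satisfies $\|w\|_{C^{2,1/2}}\lesssim\delta$.

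Define
$$u=\big(v,\ q,\ \tfrac\sigma2|x|^2\big),\qquad f=(2\sigma+1)e_4,\qquad\nu=\Delta u-f=(\Delta v,\ \Delta q,\ -1).$$
Then $f$ is constant, and $f=0$ in case (2). The map $u$ is Lipschitz, and the required lower bound follows from $|\nabla q|\ge\delta\ell r$ and $\nabla q(0)=0$.

*Step 2: supporting hyperplanes.* Fix $x\ne0$. By (3.6), the function $y\mapsto\nu(x)\cdot u(y)$ has a critical point at $y=x$. We estimate its Taylor remainder.

Since $\ell\ge1$, we have $\ell(|p|)\le\ell(|x|)\big(1+\log_+(|x|/|p|)\big)$. With $\lambda=|y-x|/|x|$, we also have $|x+s(y-x)|\ge|x|\,|1-s\lambda|$. Therefore
$$\int_0^1\ell(|x+s(y-x)|)\,ds\le\ell(|x|)\Big(1+\int_0^1\log_+\frac1{|1-s\lambda|}\,ds\Big)\le5\,\ell(|x|).$$
Indeed, the last integral is at most $\log2$ if $\lambda\le\frac12$, and at most $2/\lambda$ otherwise.

So the first order Taylor remainder of $q$ at $x$ is $\lesssim\delta\,\ell(|x|)|y-x|^2$, while $|\Delta q(x)|\lesssim\delta/\ell(|x|)$. The remainder of $v$ is $\lesssim\delta|y-x|^2$, while $|\Delta v|\lesssim\delta$. For small $\delta$ we conclude that
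$$\nu(x)\cdot(u(y)-u(x))\le\big(-\tfrac\sigma2+\tfrac14\big)|y-x|^2\qquad\text{for all }y\in\overline{B_2}.\tag{3.7}$$

*Step 3: the target.* For $\tilde u\in u+H^1_0$, the energy of $\tilde u$ minus that of $u$ equals
$$\frac12\int|\nabla(\tilde u-u)|^2-\int\nu\cdot(\tilde u-u).\tag{3.8}$$

In case (1), let $K$ be the convex hull of $u(\overline{B_2})$. By (3.7), $\nu(x)\cdot(a-u(x))\le0$ for all $a\in K$. So (3.8) is nonnegative for every admissible $\tilde u$.

In case (2), write $a'=(a_1,a_2)$ for $a\in\mathbb R^4$. Since $|v(y)-v(x)|\ge|y-x|/(2\delta)$, inequality (3.7) shows that
$$\nu(x)\cdot(a-u(x))-2\delta^2|a'-v(x)|^2\le0\tag{3.9}$$
for all $a\in u(\overline{B_2})$.

Consider the diffeomorphism $\Theta(a)=a+2\delta^2|a'|^2e_4$. Because $\nu_4=-1$, the left-hand side of (3.9) is an affine function of $\Theta(a)$. Hence (3.9) holds on
$$K=\Theta^{-1}\big(\mathrm{conv}\,\Theta(u(\overline{B_2}))\big).$$
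This set is the image of a compact convex set under a smooth diffeomorphism, so it has positive reach [Fe59, Th. 4.19]. For admissible $\tilde u$, the quantity (3.8) is at least
$$\frac12\int|\nabla(\tilde u-u)|^2-2\delta^2\int|\tilde u-u|^2.$$
For small $\delta$ this is nonnegative, by Poincaré's inequality. $\square$

## 4. The Bernoulli problem

### 4.1. The upper bound

*Proof of Theorem 5.* Let $\phi=\nabla u$. If $h$ is the harmonic replacement of $u$ in a ball $B$, minimality gives
$$\int_B|\nabla(u-h)|^2=\int_B\big(|\nabla u|^2-|\nabla h|^2\big)\le2|B|\sup|W|.$$
Thus (H1) holds with $C\Lambda$.

Next compare $u$ with $u\circ\Phi_t^{-1}$, where $\Phi_t=\mathrm{id}+t\xi$ and $\xi\in C_c^\infty(B_2,\mathbb R^d)$. The potential term becomes $\int W(u)\det D\Phi_t$, so no regularity of $W$ is needed to differentiate it. With summation over repeated indices, we obtain
$$\partial_i\Big(2\,\partial_iu\cdot\partial_ju-\big(|\nabla u|^2+W(u)\big)\delta_{ij}\Big)=0.\tag{4.1}$$

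Fix a small ball $B$. Let $A^j$ be the average of $\partial_ju$ on $B$, and set
$$Y_j=\partial_ju-A^j,\qquad\psi_j=A^j\cdot u,\qquad H_{ij}=2Y_i\cdot Y_j-\big(|Y|^2+W(u)\big)\delta_{ij}.$$
Up to a constant, the tensor in (4.1) equals
$$2\big(\partial_j\psi_i+\partial_i\psi_j-\delta_{ij}\,\mathrm{div}\,\psi\big)+H_{ij}.$$
Consequently $2\Delta\psi_j=-\partial_iH_{ij}$.

By Corollary 10, $\int_B|H|^2\lesssim\Lambda^4|B|$. If $\tilde\psi$ is the harmonic replacement of $\psi$ in $B$, testing the equation with $\psi-\tilde\psi$ gives
$$\int_B|\nabla(\psi-\tilde\psi)|^2\lesssim\Lambda^4|B|.$$
Since $A_B\cdot\phi=\mathrm{div}\,\psi$, hypothesis (H2) holds with $h_B=\mathrm{div}\,\tilde\psi$ and with $C\Lambda$ in place of $\Lambda$. Theorem 1 applies. $\square$

### 4.2. Sharpness

We work in $d=2$. Minimality of the examples rests on a perturbation of the classical null Lagrangian argument showing that holomorphic maps minimize the Dirichlet energy.

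**Lemma 14.** *There is $\varepsilon_0>0$ with the following property. Let $\varrho\ge1$ be a locally integrable Borel function on $\mathbb R^2$. Let $G$ be a symmetric matrix field and $V$ a function, both smooth away from the origin, with $|G|+|V|\le\varepsilon_0$ everywhere. Assume that*
$$S=2G-(\mathrm{tr}\,G+V)I$$
*is divergence free, and set*
$$e(y,F)=\varrho(y)|F|^2+\mathrm{tr}\big(F^TG(y)F\big)+V(y).$$
*Then for every $\eta\in H^1_0(B_2,\mathbb R^2)$, the map $\zeta=\mathrm{id}+\eta$ satisfies*
$$\int_{B_2}e(\zeta,D\zeta)\ge\int_{B_2}e(x,I)+\frac12\int_{B_2}|D\eta|^2.$$

*Proof.* Write $N=D\eta$ and $F=I+N$. We have $\int\det N=0$. Moreover,
$$\int_{B_2}\beta(\zeta)\det F=\int_{B_2}\beta\tag{4.2}$$
for every bounded Borel function $\beta$. For continuous $\beta$ this is the degree formula, extended from smooth $\eta$ by density. The general case follows because both sides are finite measures in $\beta$.

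Let $\varrho_k=\min(\varrho,k)$. Since $|F|^2-2\det F=|N|^2-2\det N\ge0$ and $\varrho_k\ge1$,
$$\varrho(\zeta)|F|^2\ge2\varrho_k(\zeta)\det F+|N|^2-2\det N.$$
Integrating and letting $k\to\infty$ gives
$$\int\varrho(\zeta)|F|^2\ge2\int\varrho+\int|N|^2.\tag{4.3}$$

For the remaining terms, with all coefficients evaluated at $\zeta$,
$$\mathrm{tr}(F^TGF)+V=(\mathrm{tr}\,G+V)\det F+S:N+O(\varepsilon_0|N|^2).$$
By (4.2), the first term on the right integrates to $\int(\mathrm{tr}\,G+V)$.

It remains to estimate $\int S(\zeta):N$. The $k$-th row of $S$ has the form $X=(\partial_2\Psi,-\partial_1\Psi)$, where $\Psi$ is Lipschitz and smooth away from the origin. The chain rule gives
$$\det D(\Psi\circ\zeta,\eta_k)=-X(\zeta)\cdot\nabla\eta_k+O(\varepsilon_0|N|^2).$$
This also holds a.e. on $\{\zeta=0\}$, where $F=0$. The left-hand side has integral zero, because $\eta_k\in H_0^1$. Hence $|\int S(\zeta):N|\lesssim\varepsilon_0\int|N|^2$. Together with (4.3), this proves the lemma for small $\varepsilon_0$. $\square$

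We now construct a family of radial maps. Let $t=\log(1/|x|)$, and let a dot denote $d/dt$. Fix a small $\varepsilon>0$. Let $\gamma:\mathbb R\to[-\varepsilon,\varepsilon]$ be smooth, vanish for $t\le0$, and satisfy $\int_0^t\gamma\ge-1$ for all $t$. Define $M(t)$ by
$$\dot M=M-\sqrt{M^2-\gamma},\qquad M=2\ \text{ for }t\le0.$$
Then $2M\dot M-\dot M^2=\gamma$, so that
$$M(t)^2=4+\int_0^t\big(\gamma+\dot M^2\big),\qquad\frac{|\gamma|}{3M}\le|\dot M|\le\frac{|\gamma|}M.\tag{4.4}$$
In particular the solution is global, and $3\le M^2\le4+t_+$.

The map $U(x)=M(t)\,x$ has tangential stretch $M$ and radial stretch $M-\dot M=\sqrt{M^2-\gamma}\ge1$. It is therefore a homeomorphism of $\mathbb R^2$ with Lipschitz inverse, and it belongs to $H^1_{\mathrm{loc}}$. With $e_r=x/|x|$,
$$DU^TDU=M^2I-\gamma\,e_r\otimes e_r.\tag{4.5}$$

If $w\in U+H_0^1(B_2,\mathbb R^2)$, then $\zeta=U^{-1}\circ w$ belongs to $\mathrm{id}+H^1_0$. By (4.5),
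$$|\nabla w|^2=M^2|D\zeta|^2-\gamma\,|D\zeta^Te_r|^2\quad\text{a.e.},\tag{4.6}$$
where the coefficients are evaluated at $\zeta$. On $\{\zeta=0\}$ both sides vanish a.e., whatever finite values are assigned to the coefficients at the origin.

Finally, fix a smooth nondecreasing function $\kappa$ with $\kappa=0$ for $t\le0$ and $\kappa=1$ for $t\ge1$.

*Proof of Theorem 6.* As in Section 3.3, the examples extend to larger $d$ by slicing. They extend to larger $m$ by adding zero components on which the potential does not depend.

(1) Take $\gamma=\varepsilon\kappa^2$. By (4.4), $M^2\ge\varepsilon t$. Define
$$b(r)=\int_0^r\sqrt{\gamma(\log(1/s))}\,ds,\qquad u(x)=\big(U(x),b(|x|)\big),\qquad\Sigma=u(\mathbb R^2).$$
The set $\Sigma$ is a radial graph over $\mathbb R^2$, smooth away from the origin. Its slope $\sqrt{\gamma/(M^2-\gamma)}$ tends to zero at the origin, so $\Sigma$ is $C^1$. By (4.5), $u$ is conformal with $|\nabla u|^2=2M^2$. It satisfies the stated lower bound.

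Let $\tilde u=(w,w_3)\in u+H^1_0$, and set $\zeta=U^{-1}\circ w=\mathrm{id}+\eta$ and $E=\{\tilde u\notin\Sigma\}$. Outside $E$ we have $w_3=b(|\zeta|)$, so $|\nabla w_3|^2=\gamma|D\zeta^Te_r|^2$ a.e. there. Thus (4.6) gives
$$|\nabla\tilde u|^2\ge M^2|D\zeta|^2-\varepsilon|D\zeta|^2\chi_E.$$
We apply Lemma 14 with $\varrho=M^2$, $G=0$ and $V=0$, and use $|D\zeta|^2\le4+2|D\eta|^2$. This yields
$$\int|\nabla\tilde u|^2+|E|\ge\int|\nabla u|^2+\big(\tfrac12-2\varepsilon\big)\int|D\eta|^2+(1-4\varepsilon)|E|.$$
For $\varepsilon\le\frac14$, the map $u$ is therefore a minimizer.

(2) Take $\gamma=\varepsilon\kappa\cos t$, whose primitive is $O(\varepsilon)$. Set
$$G=-\gamma\,e_r\otimes e_r,\qquad V=2\int_0^t\gamma-\gamma,\qquad W=V\circ U^{-1},$$
with $G(0)=0$ and $V(0)=0$. Then $|G|+|V|\lesssim\varepsilon$, and
$$S=-2\gamma\,e_r\otimes e_r+(\gamma-V)I,\qquad\mathrm{div}\,S=|x|^{-1}\big(\dot\gamma-2\gamma+\dot V\big)e_r=0$$
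away from the origin. Being bounded, $S$ is divergence free in $\mathbb R^2$.

Take $\varrho=M^2$. By (4.6), every competitor $w$ satisfies $|\nabla w|^2+W(w)=e(\zeta,D\zeta)$ a.e. For small $\varepsilon$, Lemma 14 shows that $U$ minimizes (1.2).

Finally, let $I(t)=\int_0^t\dot M^2$. By (4.4), $M^2$ is comparable to $1+I$. For $t\ge1$, the derivative $\dot I$ is comparable to $\varepsilon^2\cos^2t/(1+I)$. Hence $(1+I)^2$ grows linearly, and $M$ is comparable to $t^{1/4}$ as $t\to\infty$. Since $|U(x)|=M|x|$, the map $U$ is not Lipschitz at the origin. $\square$

### 4.3. Smooth potentials

*Proof of Proposition 7.* Let $m\ge2$. Repeat part (2) of the previous proof with
$$\gamma_T(t)=\varepsilon\,\kappa(t)\,\kappa(T-t)\cos t.$$
The map $U_T$ is now linear near the origin, and the potential $W_T$ is constant near the origin. Both are smooth. The quantities $\sup|W_T|$ and $\|\nabla U_T\|_{L^2(B_2)}$ are bounded uniformly in $T$.

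The function $M_T$ agrees with $M$ for $t\le T-1$. By (4.4),
$$|\nabla U_T(0)|^2\ge M(T-1)^2-\varepsilon,$$
which tends to infinity with $T$. So the estimate fails.

Let $m=1$. We use a local form of Modica's computation [M85]. Adding a constant, we may assume that $0\le W\le2\Lambda^2$. The minimizer is continuous by Theorem 5, so it is a smooth solution of $2\Delta u=W'(u)$.

Set $g=|\nabla u|^2$ and $P=g-W(u)\le g$. Then
$$\Delta P=2|\nabla^2u|^2-\tfrac12W'(u)^2,\qquad|\nabla g|^2\le4g|\nabla^2u|^2,\qquad\nabla g-\nabla P=W'(u)\nabla u.$$
These relations give $g\Delta P\ge\nabla g\cdot\nabla P-\frac12|\nabla P|^2$. On $\{P>0\}$ it follows that
$$\mathrm{div}\Big(\frac Pg\nabla P\Big)\ge\frac{|\nabla P|^2}g\Big(1-\frac P{2g}\Big)\ge0.$$
On $\{P>\Lambda^2\}$ we have $\frac13\le P/g\le1$. Thus $(P-\Lambda^2)_+$ is a subsolution of a uniformly elliptic equation in divergence form. The local boundedness theorem of De Giorgi and Moser gives
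$$\sup_{B_{1/2}}P\lesssim\Lambda^2+\int_{B_1}g\lesssim\Lambda^2.$$
Since $g\le P+2\Lambda^2$, the estimate follows. $\square$
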